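\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{hypo}[theo]{Standing assumption}
\newtheorem{theomain}{Theorem}
\renewcommand{\thetheomain}{\Alph{theomain}}
\newtheorem*{nota}{Notation}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Lo}{\mathrm{L}}
\newcommand{\pr}{\operatorname{\mathbb{P}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\one}{\boldsymbol{1}}
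\newcommand{\dd}{\,\mathrm{d}}

\title{Dimension-free Gaussian approximation for\\ Markov chains with a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We couple the partial sums of any finite family of observables of a Markov chain having a spectral gap with a Brownian motion. Up to a fixed power of a logarithm, the error is the factorization norm $\gamma_2$ of the family divided by the gap. Nothing is assumed on the covariance, on reversibility or on the starting point. For every family, $\gamma_2$ is the right worst-case order up to logarithmic factors, already for independent samples.

As a consequence, for every $D$, the empirical process of $\R^D$-valued observations is within a power of $\log n$ of a Kiefer process. The best previous bounds known to us are powers of $n$, for Markov chains when $D=1$, and even for independent samples when $D\ge3$.
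\end{abstract}

\section{Introduction}

\paragraph{General framework}
Consider a Markov chain $(X_k)_{k\ge0}$ on a space $\Omega$, with stationary measure $\mu_0$. To an observable $f:\Omega\to\R$ we attach the centered sums
\[S_k(f)=\sum_{i=1}^k\big(f(X_i)-\mu_0(f)\big).\]
Kloeckner \cite{Klo17} proved that a spectral gap on a Banach algebra of functions yields non-asymptotic concentration and Berry--Esseen bounds for $S_n(f)$, from any starting point. These bounds concern one observable at one time. A simulated trajectory, however, usually serves to estimate many integrals (a histogram, a distribution function) and is watched as it grows. Its fluctuations are then best described by a \emph{strong approximation}: a coupling of the whole field $(k,f)\mapsto S_k(f)$ with a Gaussian field $W_k(f)$, whose error is small compared with $\sqrt n$ for all $k\le n$ and all $f$ in a given family.

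\paragraph{A word on the dimension}
With $m$ observables the problem takes place in $\R^m$. In the interesting cases $m$ is at least of order $n$, and the covariance matrix is nearly singular. A useful bound can therefore involve neither a power of $m$ nor the smallest eigenvalue of the covariance. Some price must be paid, since counts are integers and Gaussian variables are not. We determine this price, up to logarithms, as a function of the family.

\paragraph{Previous works (1): a fixed number of observables}
For independent, identically distributed real variables with an exponential moment, Koml\'os, Major and Tusn\'ady \cite{KMT75} obtained the optimal error $O(\log n)$. Zaitsev \cite{Zai98} extended this to vectors, with constants that are powers of the dimension. Merlev\`ede and Rio \cite{MR15} reached $O(\log n)$ for one bounded observable of a geometrically ergodic chain. By spectral methods, Gou\"ezel \cite{Gou10} obtained $o(n^{1/4+\varepsilon})$ in any fixed dimension, and powers of $\log n$ are known for scalar observables of many hyperbolic systems \cite{CDKM23}.

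\paragraph{Previous works (2): empirical processes}
The classical infinite family consists of the indicator functions of the quadrants of $\R^D$. For independent samples and $D=1$, the error in \cite{KMT75} is $O(\log^2n)$ uniformly in $k\le n$. Tusn\'ady \cite{Tus77} obtained the same order at a fixed time for the uniform law on the square. For $D\ge3$, the constructions of Massart \cite{Mas89} and Rio \cite{Rio94} give $n^{1/2-1/(2D)}$ up to logarithms. Dedecker, Merlev\`ede and Rio \cite{DMR14} obtained $n^{1/3}$ up to logarithms for all $D$, for absolutely regular sequences. This is the best bound we know, both for dependent sequences when $D=1$ and for independent ones when $D\ge3$. On the other side, the lower bound that Beck \cite{Bec85} derived from discrepancy theory is only a power of $\log n$.

\paragraph{Previous works (3): transport in high dimension}
Zhai \cite{Zha18}, and then Eldan, Mikulincer and Zhai \cite{EMZ20}, showed that a sum of $n$ independent copies of a vector in the unit ball of $\R^d$ is within $\sqrt d$, times a logarithm, of a Gaussian vector in the distance $W_2$. The factor $\sqrt d$ cannot be removed, and a Euclidean bound does not say how the error is shared between directions. Another approach interpolates towards the Gaussian law and reads a Stein-type identity as a velocity field \cite{LNP15,Bon20,FK23}; see \cite{ZX26} for recent Wasserstein bounds for Markov chains. We borrow this idea.

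\paragraph{Contributions of this work}
We prove three results:
\begin{itemize}
\item a strong approximation for arbitrary finite families, with error $\gamma_2/\delta$ up to logarithms, where $\delta$ is the gap (Theorem \ref{theo:A}),
\item a lower bound showing that $\gamma_2$ is the right quantity for every family (Theorem \ref{theo:B}),
\item a polylogarithmic approximation of the empirical distribution function in every dimension (Theorem \ref{theo:C}).
\end{itemize}
They apply in the setting of \cite{Klo17}, including bounded variation observables of Bernoulli convolutions. The upper bounds also hold for geometrically ergodic chains and for chains with a gap in $L^2$. As far as we know, Theorems \ref{theo:A} and \ref{theo:C} are new even for independent samples.

The proof has two new ingredients. The first is a choice of velocity field: each term of the expansion moves mass only in the least variable of the directions it involves. This removes both the dimension and the smallest eigenvalue. The second is a halving argument, which turns the decorrelation of low-degree polynomials into loss of memory for smooth functions of the entire future sum.

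We do not find the optimal power of the logarithm, and for independent samples with $D\le2$ the results quoted above are sharper. Unlike in \cite{Klo17}, the absolute constants are not computed.

\paragraph{Structure of the article}
The results are stated in Section \ref{sec:results} and illustrated in Section \ref{sec:examples}. Section \ref{sec:mart} states the martingale theorem behind them and lists the classical tools we use. Section \ref{sec:main} contains the main estimates. Sections \ref{sec:approx}, \ref{sec:lower} and \ref{sec:df} prove Theorems \ref{theo:A}, \ref{theo:B} and \ref{theo:C}.

\section{Assumptions and main results}\label{sec:results}

The space $\Omega$ is Polish, $\mu_0$ is a stationary probability measure, and $\Lo f(x)=\E[f(X_1)\mid X_0=x]$ is the averaging operator. The law of $X_0$ need not be $\mu_0$.

\begin{nota}
We write $\bar f=f-\mu_0(f)$. Euclidean norms, including those of tensors, are denoted by $|\cdot|$. The letters $C,c$ stand for positive absolute constants, which may change from line to line. Couplings are built on enlarged probability spaces and composed by the gluing lemma.
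\end{nota}

\subsection{Assumptions}

\begin{hypo}\label{hypo:X}
$\X$ is a Banach algebra of bounded measurable real functions on $\Omega$, with $\|f\|_\infty\le\|f\|$, $\|fg\|\le\|f\|\|g\|$ and $\|\one\|=1$.
\end{hypo}

\begin{hypo}\label{hypo:L}
The operator $\Lo$ preserves $\X$, and there are $A\ge1$ and $\delta\in(0,1]$ such that for all $f\in\X$ and all $k,u\ge0$,
\[\|\Lo^kf\|\le A\|f\|\qquad\text{and}\qquad \E|\Lo^k\bar f(X_u)|\le Ae^{-\delta k}\|f\|.\]
\end{hypo}

\begin{rema}\label{rema:Klo}
In \cite{Klo17} it is assumed that $\|\Lo\|=1$ and $\|\Lo\bar f\|\le(1-\delta_0)\|\bar f\|$. Assumption \ref{hypo:L} then holds with $A=2$ and $\delta=\delta_0$, for every law of $X_0$.
\end{rema}

Taking $u=0$ gives $|\E f(X_k)-\mu_0(f)|\le Ae^{-\delta k}\|f\|$. In particular $\mu_0(g\,\Lo^k\bar f)=\lim_u\E[(g\,\Lo^k\bar f)(X_u)]$ for $f,g\in\X$, so that
\begin{equation}\label{eq:cov}
|\mu_0(g\,\Lo^k\bar f)|\le Ae^{-\delta k}\|g\|_\infty\|f\|.
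\end{equation}
The asymptotic covariance
\[\sigma(f,g)=\mu_0(\bar f\bar g)+\sum_{k\ge1}\mu_0\big(\bar f\,\Lo^k\bar g+\bar g\,\Lo^k\bar f\big)\]
is thus well defined, and it is positive semi-definite. We denote by $W$ a centered Gaussian field with $\E[W_k(f)W_{k'}(g)]=\min(k,k')\,\sigma(f,g)$.

\subsection{Gaussian approximation}

The \emph{factorization norm} $\gamma_2(f_1,\dots,f_m)$ is the infimum of the numbers $\gamma$ for which one can write
\[f_j(x)=\langle\theta_j,\upsilon(x)\rangle,\qquad |\theta_j|\le1,\quad|\upsilon(x)|\le\gamma\qquad(j\le m,\ x\in\Omega)\]
in some Hilbert space. No regularity is required of $x\mapsto\upsilon(x)$.

\begin{theomain}\label{theo:A}
Let $f_1,\dots,f_m\in\X$, let $\gamma>0$ be an upper bound for $\gamma_2(f_1,\dots,f_m)$, and let $n\ge1$. For every
\[N\ge\max\big\{2,\ n,\ m,\ A,\ \delta^{-1},\ \max_j\|f_j\|/\gamma\big\},\]
the chain can be coupled with $W$ in such a way that
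\[\pr\Big[\max_{k\le n}\,\max_{j\le m}|S_k(f_j)-W_k(f_j)|>C\,\frac{\gamma}{\delta}\,(\log N)^7\Big]\le\frac1N.\]
\end{theomain}

The regularity of the observables, like their number, only appears inside the logarithm. One has $\gamma_2\le1$ for indicator functions of disjoint sets, and for any family in the unit ball of a reproducing kernel Hilbert space whose kernel is bounded by $1$. For indicator functions of nested sets, $\gamma_2\le2+\log_2m$ by Lemma \ref{lemm:dyadic} below. In general, $\gamma_2$ agrees with the hereditary discrepancy of the matrix $(f_j(x))$ up to powers of $\log m$ \cite{MNT20}.

\subsection{A lower bound}

\begin{theomain}\label{theo:B}
Let $\Omega$ be finite and let $f_1,\dots,f_m$ be functions with a common zero. There is a probability measure $\mu_0$ on $\Omega$ such that, for independent $X_k$ of law $\mu_0$, every $n\ge4m$ and every coupling with $W$,
\[\pr\Big[\max_{j\le m}|S_n(f_j)-W_n(f_j)|\ge c\,\frac{\gamma_2(f_1,\dots,f_m)}{\log 2m}\Big]\ge\frac12.\]
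\end{theomain}

Adding a common zero to $\Omega$ does not change $\gamma_2$.

\begin{rema}
The factor $\delta^{-1}$ in Theorem \ref{theo:A} is also needed. Let the chain on $\{-1,1\}$ change sign with probability $\delta\le1/4$, and let $f(x)=x$. Then $\sigma(f,f)=(1-\delta)/\delta$. At time $k=\lceil1/\delta\rceil$ we have $|S_k(f)|\le k$, whereas $|W_k(f)|\ge2k$ with probability at least $c$.
\end{rema}

\subsection{Empirical distribution functions}

Let $\phi=(\phi^1,\dots,\phi^D):\Omega\to\R^D$ be measurable. For $x\in\R^D$, let $q_x$ be the indicator function of $\{\phi^1\le x^1,\dots,\phi^D\le x^D\}$. Then $S_k(q_x)$ is the empirical process of the observations $\phi(X_i)$, and $W_k(q_x)$ is the associated Kiefer process.

\begin{theomain}\label{theo:C}
Assume that the indicator functions of the sets $\{\phi^a\le y\}$ and $\{\phi^a<y\}$, for $a\le D$ and $y\in\R$, belong to $\X$ with norm at most $M$, where $M\ge1$. For every $N\ge\max\{2,n,A,M,\delta^{-1}\}$, the chain can be coupled with a version of $W$ so that, on an event of probability at least $1-1/N$,
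\[\max_{k\le n}\,\sup_{x\in\R^D}|S_k(q_x)-W_k(q_x)|\le C_D\,\delta^{-1}(\log N)^{D+7},\]
where $C_D$ depends only on $D$. If Assumption \ref{hypo:L} holds for all starting points with the same constants, there is a single coupling for which, almost surely,
\[\sup_{x\in\R^D}|S_n(q_x)-W_n(q_x)|=O\big((\log n)^{D+8}\big).\]
\end{theomain}

No regularity of the law of $\phi$ is needed.

\paragraph{Application to dynamical systems}
When $\Lo$ is the normalized transfer operator of a map, the stationary chain read backwards is an orbit of this map (see \cite{Klo17}). Reversing the increments of $W$ on $[0,n]$ preserves its law. Theorem \ref{theo:A} and the first part of Theorem \ref{theo:C} therefore hold for Birkhoff sums, with doubled constants.

\section{Examples}\label{sec:examples}

\subsection{Independent samples and ergodic chains}

Let $\X$ be the space of bounded measurable functions with the uniform norm. Then $M=1$ for every $\phi$, and Assumption \ref{hypo:L} holds in the following cases:
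\begin{itemize}
\item independent samples, with $A=2$ and $\delta=1$, and more generally uniformly ergodic chains, from every starting point;
\item chains with $|\Lo^k\bar f|\le Ve^{-\delta k}\|f\|_\infty$ for a function $V$ such that $\sup_u\E V(X_u)<\infty$, which is the usual situation under geometric ergodicity;
\item chains for which $\Lo$ has norm at most $e^{-\delta}$ on the centered functions of $L^2(\mu_0)$, provided $X_0$ has a density in $L^2(\mu_0)$; one takes for $A$ the norm of this density.
\end{itemize}
In particular, for every law on $\R^D$, the empirical process of an independent sample is almost surely within $O((\log n)^{D+8})$ of a Kiefer process.

\subsection{Visit counts on the hypercube}

Start from a vertex of $\{0,1\}^p$, and at each step resample a uniformly chosen coordinate. The last case above applies with $\delta=1/p$ and $A=2^{p/2}$. The indicator functions of the $2^p$ vertices have $\gamma_2=1$. For $n\ge2^p$, all the visit counts are thus jointly Gaussian up to an error $Cp(\log n)^7$. Each of the Gaussian variables has standard deviation at least $(n2^{-p-1})^{1/2}$ at time $n$. The error is therefore negligible as soon as $n\ge p^{17}2^p$ and $p\to\infty$.

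\subsection{Bernoulli convolutions}

Fix $\lambda\in(1/2,1)$ and let $X_{k+1}=\lambda X_k\pm\lambda$ with independent fair signs, on the interval $|x|\le\lambda/(1-\lambda)$. The stationary measure is the Bernoulli convolution of parameter $\lambda$. As in \cite{Klo17}, take for $\X$ the functions of bounded variation, with $\|f\|=\|f\|_\infty+\var f$.

Let $b$ be the least integer with $\lambda^b<1/2$. Then $\Lo^bf$ is an average of $2^b$ functions $f\circ T$ with $T$ affine, and the two extreme maps $T$ have disjoint images. Hence $\var\Lo^bf\le(1-2^{-b})\var f$, and Assumption \ref{hypo:L} holds for all starting points with $A=2$ and $\delta=2^{-b}/b$. Theorem \ref{theo:C} applies with $D=1$ and $M=2$, whether or not the stationary measure is absolutely continuous.

\section{Connection with martingale theory}\label{sec:mart}

Theorem \ref{theo:A} will follow from a statement about a single martingale sum. Its mixing hypothesis only involves polynomials, which is why an algebra of functions is the natural setting. The hypothesis is automatic for independent vectors.

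\begin{theo}\label{theo:mart}
Let $N$ exceed a suitable absolute constant and let $n,d,m\le N$. Let $\xi_1,\dots,\xi_n$ be martingale differences in $\R^d$ for a filtration $(\F_u)_{u\ge0}$, with $|\xi_i|\le1$. Assume that for all $u\ge0$, all $k\ge1$, and every product $Q$ of $k$ coordinates of vectors $\xi_i$ with $i>u+k$ (repetitions allowed),
\begin{equation}\label{eq:H}
\E\big|\E[Q\mid\F_u]-\E Q\big|\le N^{-20k}.
\end{equation}
Let $\theta_1,\dots,\theta_m$ be vectors of norm at most $1$, and put $\|y\|_\Theta=\max_j|\langle\theta_j,y\rangle|$. Then $S=\sum_i\xi_i$ can be coupled with a centered Gaussian vector $G$ of the same covariance so that
\[\pr\big[\|S-G\|_\Theta>C(\log N)^5\big]\le1/N.\]
\end{theo}

We use three classical results.

\emph{Strassen's theorem} \cite{Str65}. Let $Z,Z'$ be random vectors. Suppose that for every compact set $E$, the probability that $Z\in E$ exceeds by at most $\varepsilon$ the probability that $\min_{x\in E}\|Z'-x\|_\Theta\le R$. Then there is a coupling with $\pr[\|Z-Z'\|_\Theta>R]\le\varepsilon$.

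\emph{Hermite tensors} \cite[Chapters 3 and 5]{Jan97}. Let $g$ be a standard Gaussian vector and $H_k(x)=(-1)^ke^{|x|^2/2}\nabla^ke^{-|x|^2/2}$. If $\Gamma$ is positive definite, $f$ is bounded and Lipschitz, and $F(y)=\E f(y+\Gamma^{1/2}g)$, integration by parts gives
\begin{equation}\label{eq:ipp}
\partial_{v_0}\cdots\partial_{v_k}F(y)=\E\Big[\langle\nabla f(y+\Gamma^{1/2}g),v_0\rangle\,\big\langle H_k(g),\Gamma^{-1/2}v_1\otimes\dots\otimes\Gamma^{-1/2}v_k\big\rangle\Big].
\end{equation}
For every tensor $U$ of order $k$ and every $p\ge2$, hypercontractivity gives
\begin{equation}\label{eq:hyper}
\|\langle H_k(g),U\rangle\|_{L^p}\le p^{k/2}\sqrt{k!}\,|U|.
\end{equation}

\emph{Pinelis' inequality} \cite[Theorem 3.4]{Pin94}. Let $d_i$ be martingale differences in a Hilbert space, with $|d_i|\le2$. For $x,v>0$, the probability that the conditional variances of the $d_i$ have sum at most $v$, while $|\sum_id_i|>\sqrt{2vx}+2x$, is at most $2e^{-x}$. (To apply the cited statement, stop the martingale before that sum exceeds $v$.)

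We also need the standard factorization of the order relation.

\begin{lemm}\label{lemm:dyadic}
For $1\le i,k\le2^J$ there are vectors $e(i),e'(k)\in\{0,1\}^{2^{J+1}}$, of squared norm at most $J+1$, such that $\langle e(i),e'(k)\rangle=\one_{i\le k}$.
\end{lemm}

\begin{proof}
Use one coordinate for each dyadic subinterval of $\{1,\dots,2^J\}$. Let $e(i)$ mark the intervals containing $i$, and let $e'(k)$ mark a partition of $\{1,\dots,k\}$ into dyadic intervals of distinct lengths.
\end{proof}

\section{Main estimates}\label{sec:main}

We work under the hypotheses of Theorem \ref{theo:mart}. We set $\xi_i=0$ for $i>n$, take $\F_u$ trivial for $u<0$, and define
\[\Lambda=\log N,\quad r=\lceil20\Lambda\rceil,\quad\ell=2r+2,\quad w=\ell+1,\quad B=r\ell,\quad s=(20B\Lambda)^2.\]
Thus $r,\ell,w$ are of order $\Lambda$, $\sqrt s$ is of order $\Lambda^3$, and $2^{-r}\le N^{-13}$. We use freely that $N$ is large.

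\subsection{Loss of memory}

Call an entire function $\Phi$ on $\C^d$ \emph{tame} if $|\Phi(y)|\le2$ whenever $|\im y|\le\sqrt s$. Conditional expectations are computed with regular conditional laws, so they are continuous in the parameters.

\begin{lemm}\label{lemm:memory}
Let $\Phi$ be tame, $\tau\in[0,1]$, $u\ge0$ and $T=\tau\sum_{i>u+\ell}\xi_i$. Then
\[\E\sup_{y\in\R^d}\big|\E[\Phi(y+T)\mid\F_u]-\E\Phi(y+T)\big|\le N^{-5}.\]
\end{lemm}

The proof opens a gap in the middle of the sum by an expansion in the manner of Tikhomirov \cite{Tik80}, and then treats the two halves recursively. Complex coefficients keep the loss at each halving bounded.

\begin{proof}
A \emph{pattern} of length $p$ is a vector $z\in\C^p$ with $|z_i|\le3$ for all $i$ and $z_i\in[0,1]$ for $i\le p-B$. Put
\[T_{u,z}=\sum_{i=1}^pz_i\,\xi_{u+\ell+i},\qquad\Psi_{u,z}(y)=\E[\Phi(y+T_{u,z})\mid\F_u]-\E\Phi(y+T_{u,z}).\]
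For a pattern, $|\im T_{u,z}|\le3B$. Write $\|\Psi\|_h=\sup_{|\im y|\le h}|\Psi(y)|$. Let $\omega(p,h)$ be the supremum of $\E\|\Psi_{u,z}\|_h$ over all $u\ge0$ and all patterns of length at most $p$, with $\omega(p,h)=0$ for $p<1$. We claim that
\begin{equation}\label{eq:rec}
\omega(p,h)\le6\,\omega(3p/4,h+3B)+5N^{-13}\qquad\text{whenever }h+48B\le\sqrt s.
\end{equation}

\emph{Patterns of length at most $8B$.} Here $|T_{u,z}|\le24B$. For $|\im y|\le h$, the function $\zeta\mapsto\Phi(y+\zeta T_{u,z})$ is bounded by $2$ on the disc $|\zeta|\le2$. Replacing $\Phi(y+T_{u,z})$ by its Taylor polynomial of degree $r$ at $y$ therefore costs at most $2\cdot2^{-r}$.

For $k\le r$, the part of degree $k$ of this polynomial is a sum of at most $d^k$ monomials in the coordinates of $T_{u,z}$. Their coefficients are deterministic functions of $y$. They are bounded by $2$, by Cauchy's estimate on the unit polydisc of the at most $r$ variables involved. Each monomial is a combination of products to which \eqref{eq:H} applies, with coefficients of total modulus at most $(24B)^k$. Hence
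\[\E\|\Psi_{u,z}\|_h\le4\cdot2^{-r}+2\sum_{k\ge1}(24BdN^{-20})^k\le5N^{-13}.\]

\emph{Patterns of length $p>8B$.} Let $a=\lceil p/2\rceil$ and $I_k=(a+(k-1)\ell,\,a+k\ell]$ for $1\le k\le r$. These intervals lie in $[1,p-B]$. Let $H(\zeta_1,\dots,\zeta_r)$ be the function $\Psi$ obtained after multiplying the entries of $z$ in each $I_k$ by $\zeta_k$.

An entire function $\varrho$ of one variable satisfies $\varrho(1)=\varrho(0)+\int\varrho\dd\nu$, where $\nu$ is the measure $\mathrm d\zeta/(2\pi i\,\zeta(\zeta-1))$ on the circle $|\zeta|=3$. The total variation of $\nu$ is at most $1/2$. Applying this to each variable in turn,
\begin{equation}\label{eq:expand}
\Psi_{u,z}=\sum_{k=1}^r\int H(\zeta_1,\dots,\zeta_{k-1},0,1,\dots,1)\dd\nu^{\otimes(k-1)}+\int H\dd\nu^{\otimes r}.
\end{equation}
In the last term, the modified sum has imaginary part of norm at most $6B$. This term thus has $\|\cdot\|_h$-norm at most $4\cdot2^{-r}$.

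In the $k$-th term, the modified sum has a gap of length $\ell$. It can be written $T'+T''$ with $T'=T_{u,z'}$, $T''=T_{u',z''}$ and $u'=u+a+k\ell$. Here $z'$ consists of the first $a+(k-1)\ell$ modified entries, and $z''$ of the entries after $I_k$. Both are patterns of length at most $3p/4$, and $T'$ is $\F_{u'}$-measurable. Let $\pi$ be the law of $T''$. Conditioning first on $\F_{u'}$ shows that the integrand, evaluated at $y$, equals
\[\int\Psi_{u,z'}(y+v)\dd\pi(v)+\E\big[\Psi_{u',z''}(y+T')\mid\F_u\big]-\E\Psi_{u',z''}(y+T').\]
The expectation of its $\|\cdot\|_h$-norm is therefore at most $3\,\omega(3p/4,h+3B)$. Since $\sum_k2^{-(k-1)}\le2$, this proves \eqref{eq:rec}.

Finally, iterate \eqref{eq:rec} from $(p,h)=(n,0)$ a number $J=\lfloor\Lambda/\log(4/3)\rfloor+1\le4\Lambda$ of times. This is allowed because $3BJ+48B\le\sqrt s$. As $(3/4)^Jn<1$, we get $\omega(n,0)\le6^JN^{-13}\le6N^{6.3-13}\le N^{-5}$.
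\end{proof}

\subsection{Sums of local polynomials}

Let $\Sigma=\sum_i\E[\xi_i\otimes\xi_i]$ be the covariance of $S$. Put
\[\Delta_i=\xi_i+\dots+\xi_{i+\ell},\qquad v_{i,0}=\xi_i,\qquad v_{i,b}=\Delta_i\quad(b\ge1).\]
Martingale differences are orthogonal, so for every $b$,
\begin{equation}\label{eq:v}
|v_{i,b}|\le w\qquad\text{and}\qquad\sum_i\E[v_{i,b}\otimes v_{i,b}]\le w\Sigma.
\end{equation}

\begin{lemm}\label{lemm:local}
Let $1\le k\le r$, let $P$ be a linear map from $(\R^d)^{\otimes(k+1)}$ to a Euclidean space, and let $Q_i=P(v_{i,0}\otimes\dots\otimes v_{i,k})$. With probability at least $1-N^{-8}$,
\[\Big|\sum_i(Q_i-\E Q_i)\Big|\le C\Lambda\Big(\sum_i\E|Q_i|^2\Big)^{1/2}+C\Lambda^2w^{k+1}\|P\|_{\mathrm{op}}.\]
\end{lemm}

\begin{proof}
We may assume $w^{k+1}\|P\|_{\mathrm{op}}=1$, so that $|Q_i|\le1$. Write $\E_i$ for the conditional expectation given $\F_{i-\ell-1}$. Each coordinate of $w^{-k-1}v_{i,0}\otimes\dots\otimes v_{i,k}$ is a combination of products of $k+1$ coordinates of $\xi_i,\dots,\xi_{i+\ell}$, with coefficients of total modulus at most $1$. Since $2k+2\le\ell$, hypothesis \eqref{eq:H} gives
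\[\E|\E_iQ_i-\E Q_i|\le(dN^{-20})^{k+1},\qquad\E\big|\E_i|Q_i|^2-\E|Q_i|^2\big|\le(dN^{-20})^{2k+2}.\]
By Markov's inequality, outside an event of probability $N^{-30}$,
\[\sum_i|\E_iQ_i-\E Q_i|\le1\qquad\text{and}\qquad\sum_i\big|\E_i|Q_i|^2-\E|Q_i|^2\big|\le1.\]

The vector $Q_i$ is $\F_{i+\ell}$-measurable. Along each residue class modulo $2\ell+1$, the $Q_i-\E_iQ_i$ are thus martingale differences, bounded by $2$. Apply Pinelis' inequality to each class with $x=10\Lambda$ and $v=1+\sum\E|Q_i|^2$, the sum being over that class. Adding the $2\ell+1$ bounds and using the Cauchy--Schwarz inequality gives the result.
\end{proof}

\subsection{The velocity field}

Let $g$ be a standard Gaussian vector independent of the $\xi_i$. For $t\in[0,1]$ put
\[\Gamma_t=sI+t\Sigma,\qquad Z_t=\sqrt{1-t}\,S+\Gamma_t^{1/2}g,\qquad\kappa_t=\frac1{t+1/n}.\]
Since $\Sigma\le nI$, we have $\Sigma\le\kappa_t\Gamma_t$. Note also that $1/2\le\kappa_t\le N$.

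\begin{lemm}\label{lemm:velocity}
There is an absolute constant $C_1$ such that for each $t\in(0,1)$ there is a random vector $V_t$, function of $g$ and of the $\xi_i$, with the following properties:
\begin{enumerate}
\item for every bounded $1$-Lipschitz function $f$ on $\R^d$,
\[\Big|\frac{\mathrm d}{\mathrm dt}\E f(Z_t)-\E\langle\nabla f(Z_t),V_t\rangle\Big|\le\frac{N^{-2}}{\sqrt{1-t}};\]
\item $\E\big(\|V_t\|_\Theta-C_1\Lambda^4\kappa_t\big)_+\le N^{-2}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $\tau=\sqrt{1-t}$, $\Gamma=\Gamma_t$, $\kappa=\kappa_t$ and $F(y)=\E f(y+\Gamma^{1/2}g)$.

\emph{Step 1: expansion.} By the heat equation,
\begin{equation}\label{eq:heat}
\frac{\mathrm d}{\mathrm dt}\E f(Z_t)=-\frac1{2\tau}\sum_i\E\langle\xi_i,\nabla F(\tau S)\rangle+\frac12\E\langle\nabla^2F(\tau S),\Sigma\rangle.
\end{equation}
For $|v|\le1$, the function $\partial_vF$ is the convolution of a function bounded by $1$ with the Gaussian density of covariance $\Gamma\ge sI$. It extends to an entire function bounded by $\exp(|\im y|^2/2s)$, and so it is tame.

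We have $S-\Delta_i=\sum_{j<i}\xi_j+\sum_{j>i+\ell}\xi_j$. Apply Lemma \ref{lemm:memory} with $u=i$ to each partial derivative of $F$. Up to an error $N^{-5}$ in $L^1$, its conditional expectation at $\tau(S-\Delta_i)$ given $\F_i$ is a function of $\sum_{j<i}\xi_j$. Since $\E[\xi_i\mid\F_{i-1}]=0$,
\[\big|\E\langle\xi_i,\nabla F(\tau S-\tau\Delta_i)\rangle\big|\le dN^{-5}.\]
On the other hand, Cauchy's estimate on the disc of radius $2$ gives
\[\Big|\langle\xi_i,\nabla F(\tau S-\tau\Delta_i)\rangle-\sum_{k=0}^r\frac{(-\tau)^k}{k!}\big\langle\nabla^{k+1}F(\tau S),\xi_i\otimes\Delta_i^{\otimes k}\big\rangle\Big|\le2\cdot2^{-r}.\]
The terms $k=0$ are those of the first sum in \eqref{eq:heat}. Moreover $\sum_i\E[\xi_i\otimes\Delta_i]=\Sigma$. Up to an error of at most $N^{-2}/\tau$, the derivative \eqref{eq:heat} is therefore equal to
\begin{equation}\label{eq:series}
\sum_{k=1}^rc_k\,\E\big\langle\nabla^{k+1}F(\tau S),T_k\big\rangle,\qquad c_k=\frac{(-1)^k\tau^{k-1}}{2\,k!},
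\end{equation}
where
\[T_1=\sum_i\big(\xi_i\otimes\Delta_i-\E[\xi_i\otimes\Delta_i]\big),\qquad T_k=\sum_i\xi_i\otimes\Delta_i^{\otimes k}\quad(k\ge2).\]

\emph{Step 2: choice of the velocity.} Put $\lambda_j=2^js$ for $j\ge0$, and let $\Pi_j$ be the spectral projection of $\Gamma$ on $[\lambda_j,2\lambda_j)$. At most $2\Lambda$ of these projections are non-zero, and we only consider those. With the obvious meaning for $\Pi_{>j}$ and $\Pi_{\ge j}$, the identity of $(\R^d)^{\otimes(k+1)}$ decomposes as
\[\sum_j\sum_{a=0}^k\Pi_{>j}^{\otimes a}\otimes\Pi_j\otimes\Pi_{\ge j}^{\otimes(k-a)}.\]
Here $j$ is the lowest spectral band that occurs, and $a$ is the first factor lying in it. We apply this decomposition to $T_k$. In the term $(j,a)$ we use \eqref{eq:ipp}, leaving on $f$ the derivative that corresponds to the factor $a$.

Explicitly, given $(k,j,a)$, set $R_b=\Gamma^{-1/2}\Pi_{>j}$ for $b<a$ and $R_b=\Gamma^{-1/2}\Pi_{\ge j}$ for $b>a$. For $\theta\in\R^d$, let
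\[Q_i=\langle\Pi_j\theta,v_{i,a}\rangle\bigotimes_{0\le b\le k,\ b\ne a}R_bv_{i,b},\qquad U_{k,j,a}(\theta)=\begin{cases}\sum_i(Q_i-\E Q_i)&\text{if }k=1,\\ \sum_iQ_i&\text{if }k\ge2.\end{cases}\]
These tensors are linear in $\theta$, so we can define $V_t$ by
\begin{equation}\label{eq:V}
\langle\theta,V_t\rangle=\sum_{k=1}^rc_k\sum_{j,a}\big\langle H_k(g),U_{k,j,a}(\theta)\big\rangle.
\end{equation}
By \eqref{eq:ipp}, applied conditionally on the $\xi_i$, the sum \eqref{eq:series} equals $\E\langle\nabla f(Z_t),V_t\rangle$. This proves (1).

\emph{Step 3: size of the tensors.} Fix $\theta$ with $|\theta|\le1$ and fix $(k,j,a)$. Put $\beta=w/\sqrt s$ and $\alpha_i=\langle\Pi_j\theta,v_{i,a}\rangle$. From \eqref{eq:v} and $\Sigma\le\kappa\Gamma$ we get
\begin{equation}\label{eq:three}
\sum_i\E\alpha_i^2\le2w\kappa\lambda_j|\Pi_j\theta|^2,\qquad\|R_b\|_{\mathrm{op}}\le\lambda_j^{-1/2},\qquad R_b\Sigma R_b\le\kappa I.
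\end{equation}
The large factor $\lambda_j$ in the first bound will be cancelled by the second one; this is the reason for the choice made in Step 2. First,
\[\sum_i\E|Q_i|^2\le2w\kappa\lambda_j|\Pi_j\theta|^2\,(w^2/\lambda_j)^k\le2w^3\kappa\,\beta^{2k-2}|\Pi_j\theta|^2.\]
Lemma \ref{lemm:local} applies with $w^{k+1}\|P\|_{\mathrm{op}}\le w\beta^k|\Pi_j\theta|\le\beta^{k-1}|\Pi_j\theta|$. With probability at least $1-N^{-8}$, we thus have
\begin{equation}\label{eq:fluct}
\Big|\sum_i(Q_i-\E Q_i)\Big|\le C\Lambda^{5/2}\kappa\,\beta^{k-1}|\Pi_j\theta|.
\end{equation}

Now let $k\ge2$, and let $Y$ be a unit tensor of order $k$. Choose $b\ne a$, and view $Y$ as a linear map from the factor $b$ to the $k-1$ remaining ones; its Hilbert--Schmidt norm is $1$. Then
\[|\langle Y,Q_i\rangle|\le|\alpha_i|\,|YR_bv_{i,b}|\,(w^2/\lambda_j)^{(k-1)/2},\]
and $\sum_i\E|YR_bv_{i,b}|^2\le w\kappa$ by \eqref{eq:v} and \eqref{eq:three}. The Cauchy--Schwarz inequality, followed by a supremum over $Y$, gives
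\begin{equation}\label{eq:mean}
\Big|\sum_i\E Q_i\Big|\le\sqrt2\,w\kappa\,\lambda_j^{1/2}(w^2/\lambda_j)^{(k-1)/2}|\Pi_j\theta|\le\sqrt2\,w^2\kappa\,\beta^{k-2}|\Pi_j\theta|.
\end{equation}

\emph{Step 4: size of the velocity.} Let $\mathcal G$ be the event that \eqref{eq:fluct} holds for all $\theta\in\{\theta_1,\dots,\theta_m\}$ and all $(k,j,a)$. It depends only on the $\xi_i$, and $\pr[\mathcal G^c]\le N^{-6}$. Write $\E_g$ for the expectation over $g$ alone. Take $p=6\Lambda$, so that $\beta\sqrt p\le1$, and note that $\sum_j|\Pi_j\theta|\le\sqrt{2\Lambda}$. On $\mathcal G$, for each of our $m$ vectors $\theta$, we deduce from \eqref{eq:hyper}, \eqref{eq:V}, \eqref{eq:fluct} and \eqref{eq:mean} that
\[\big(\E_g|\langle\theta,V_t\rangle|^p\big)^{1/p}\le C\sqrt\Lambda\,\kappa\,\big(\Lambda^{5/2}\sqrt p+w^2p\big)\sum_{k\ge1}\frac{k+1}{\sqrt{k!}}\le\frac{C_1\Lambda^4\kappa}{e}\]
for a suitable $C_1$. Put $v=C_1\Lambda^4\kappa$. Since $(x-v)_+\le x^p/v^{p-1}$ for $x\ge0$, on $\mathcal G$ we have
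\[\E_g(\|V_t\|_\Theta-v)_+\le mve^{-p}\le N^{-3}.\]
In all cases $|U_{k,j,a}(\theta)|\le2nw$, and \eqref{eq:hyper} with $p=2$ gives $\E_g\|V_t\|_\Theta\le C\Lambda^2mn\le N^3$. The event $\mathcal G^c$ thus contributes at most $N^{-3}$, which proves (2).
\end{proof}

\section{Gaussian approximation}\label{sec:approx}

\subsection{Proof of Theorem \ref{theo:mart}}

Let $E\subset\R^d$ be compact and non-empty, and put $\rho(y)=\min_{x\in E}\|y-x\|_\Theta$. Choose a smooth function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[2,\infty)$, with $-1\le\chi'\le0$. Set
\[R(t)=C_1\Lambda^4\int_0^t\kappa_{t'}\dd t',\qquad f_t(y)=\chi\big(\rho(y)-R(t)\big).\]
Then $R(1)\le C\Lambda^5$, and each $f_t$ is $1$-Lipschitz. At every point where $\rho$ is differentiable, hence almost everywhere, and for every vector $V$,
\[\partial_tf_t+\langle\nabla f_t,V\rangle\ge|\chi'(\rho-R(t))|\,\big(R'(t)-\|V\|_\Theta\big)\ge-\big(\|V\|_\Theta-R'(t)\big)_+.\]
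The vector $Z_t$ has a density, so Lemma \ref{lemm:velocity} yields
\[\frac{\mathrm d}{\mathrm dt}\E f_t(Z_t)\ge-N^{-2}\big(1+(1-t)^{-1/2}\big).\]
Integrating over $(0,1)$,
\[\pr[Z_0\in E]\le\E f_0(Z_0)\le\E f_1(Z_1)+3N^{-2}\le\pr[\rho(Z_1)\le R(1)+2]+3N^{-2}.\]
By Strassen's theorem, the laws of $Z_0$ and $Z_1$ can be coupled so that $\|Z_0-Z_1\|_\Theta\le R(1)+2$ outside an event of probability $3N^{-2}$.

Now $Z_0=S+\sqrt s\,g$, and $Z_1$ has the law of $G+\sqrt s\,g'$ with $g'$ standard Gaussian and independent of $G$. Each of $\|\sqrt s\,g\|_\Theta$ and $\|\sqrt s\,g'\|_\Theta$ is at most $3\sqrt{s\Lambda}\le C\Lambda^4$, outside an event of probability $2mN^{-9/2}$. The theorem follows.\qed

\subsection{Proof of Theorem \ref{theo:A}}

Replacing $N$ by a fixed power, we may assume that it is large. We put $\Lambda=\log N$ and, by homogeneity, assume $\gamma=1/2$.

\paragraph{A regular factorization}
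Write $\mathbf f=(f_1,\dots,f_m)$. There is a factorization $\mathbf f(x)=T\upsilon(x)$ with $|\upsilon(x)|\le1$, where $T$ maps a Hilbert space to $\R^m$ and the diagonal entries of $TT^*$ are at most $1$. Put $H=I+TT^*$, $\varphi=H^{-1/2}\mathbf f$, and let $h_j$ be the $j$-th column of $H^{1/2}$. Since $H^{-1/2}T$ and $H^{-1/2}$ are contractions,
\[f_j=\langle h_j,\varphi\rangle,\qquad|h_j|\le\sqrt2,\qquad|\varphi(x)|\le1,\qquad\|\langle v,\varphi\rangle\|\le N^2|v|\quad(v\in\R^m).\]

\paragraph{Martingale blocks}
We use a truncated form of Gordin's decomposition \cite{Gor69}. Let $K=\lceil100\Lambda/\delta\rceil$, so that $K\le N^2$ and $e^{-\delta K}\le N^{-100}$. Put
\[\psi=\sum_{k=0}^{K-1}\Lo^k\bar\varphi,\qquad\zeta_k=\psi(X_k)-\Lo\psi(X_{k-1}),\qquad Y_i=\sum_{k=(i-1)K+1}^{iK}\zeta_k.\]
The $Y_i$ are martingale differences for $\F_u=\sigma(X_0,\dots,X_{uK})$. We have $|\psi|,|\Lo\psi|\le2K$ and
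\[\sum_{k=a+1}^b\zeta_k=\sum_{k=a+1}^b(\bar\varphi-\Lo^K\bar\varphi)(X_k)+\Lo\psi(X_b)-\Lo\psi(X_a).\]
In particular $|Y_i|\le8K$. By Assumption \ref{hypo:L}, $\E\sum_{k\le n}|\Lo^K\bar\varphi(X_k)|\le N^{-95}$. Outside an event of probability $N^{-2}$, we thus have
\begin{equation}\label{eq:gordin}
\max_{k\le n}\Big|S_k(\varphi)-\sum_{i\le k/K}Y_i\Big|\le6K+1.
\end{equation}

Let $Q$ be a product of $k$ coordinates of vectors $Y_i$ with $i>u+k$. It is a sum of $(2K)^k$ products $\pm g_1(X_{t_1})\cdots g_k(X_{t_k})$, where $u_0:=(u+k)K\le t_1\le\dots\le t_k$ and $\|g_j\|\le2KAN^2$. The conditional expectation of such a product given $X_0,\dots,X_{u_0}$ is, up to sign, the value at $X_{u_0}$ of
\[\Lo^{t_1-u_0}\big(g_1\,\Lo^{t_2-t_1}(g_2\cdots)\big).\]
Since $\X$ is a Banach algebra, it follows that $\E[Q\mid\F_u]=\Lo^{kK}h(X_{uK})$ for some $h\in\X$ with $\|h\|\le(4K^2A^2N^2)^k\le(4N^8)^k$. Assumption \ref{hypo:L} then gives
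\begin{equation}\label{eq:check}
\E\big|\E[Q\mid\F_u]-\E Q\big|\le2Ae^{-\delta kK}(4N^8)^k\le N^{-60k}.
\end{equation}

\paragraph{Turning time into a direction}
Apply Lemma \ref{lemm:dyadic} with $J=\lceil\log_2n\rceil$. Consider the vectors and directions
\[\xi_i=\frac{e(i)\otimes Y_i}{8K\sqrt{J+1}}\quad(i\le n),\qquad\frac{e'(k)\otimes h_j}{\sqrt{2(J+1)}}\quad(k\le n,\ j\le m).\]
All have norm at most $1$. The dimension and the number of directions are at most $N^3$. By \eqref{eq:check}, Theorem \ref{theo:mart} applies with $N^3$ in place of $N$.

Let $\Sigma_i$ be the covariance of $Y_i$. By orthogonality, $\sum_ie(i)\otimes Y_i$ has the same covariance as $\sum_ie(i)\otimes\Sigma_i^{1/2}\eta_i$, where the $\eta_i$ are independent standard Gaussian vectors of $\R^m$. We obtain a coupling with such vectors for which, outside an event of probability $N^{-3}$,
\begin{equation}\label{eq:coupled}
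\max_{k\le n,\ j\le m}\Big|\Big\langle h_j,\sum_{i\le k}\big(Y_i-\Sigma_i^{1/2}\eta_i\big)\Big\rangle\Big|\le CK(J+1)\Lambda^5\le C\delta^{-1}\Lambda^7.
\end{equation}

\paragraph{Comparison of covariances}
Let $\Sigma_*$ be the matrix $(\sigma(\varphi_a,\varphi_b))_{a,b}$. For a unit vector $v$, put $f=\langle v,\varphi\rangle$ and $\psi_v=\langle v,\psi\rangle$. Then $\E\langle v,\zeta_k\rangle^2=\E\vartheta(X_{k-1})$, where $\vartheta=\Lo(\psi_v^2)-(\Lo\psi_v)^2$ has norm at most $8N^{11}$. For $k>K$, this expectation is within $8N^{-88}$ of
\[\mu_0(\vartheta)=\mu_0\big((\psi_v-\Lo\psi_v)(\psi_v+\Lo\psi_v)\big)=\mu_0\Big((\bar f-\Lo^K\bar f)\Big(\bar f+2\sum_{0<k'<K}\Lo^{k'}\bar f+\Lo^K\bar f\Big)\Big).\]
By \eqref{eq:cov}, $|\mu_0(\vartheta)-\sigma(f,f)|\le N^{-90}$. Hence $\|\Sigma_i-K\Sigma_*\|_{\mathrm{op}}\le N^{-2}$ for all $i\ge2$. Since $\|\Sigma_i\|_{\mathrm{op}}\le64K^2$ for all $i$, we also get $\|K\Sigma_*\|_{\mathrm{op}}\le65K^2$. Positive semi-definite matrices satisfy $\|P^{1/2}-P'^{1/2}\|_{\mathrm{op}}^2\le\|P-P'\|_{\mathrm{op}}$, so
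\[\sum_{i\le n}\big\|\Sigma_i^{1/2}-(K\Sigma_*)^{1/2}\big\|_{\mathrm{op}}^2\le CK^2.\]

Let $\mathbf W$ be a Brownian motion of covariance $\Sigma_*$ with $\mathbf W_{iK}-\mathbf W_{(i-1)K}=(K\Sigma_*)^{1/2}\eta_i$, the bridges between these times being independent of everything else. Set $W_k(f_j)=\langle h_j,\mathbf W_k\rangle$; this field has the required law. Each variable
\[\Big\langle h_j,\mathbf W_k-\sum_{i\le k/K}\Sigma_i^{1/2}\eta_i\Big\rangle\qquad(k\le n,\ j\le m)\]
is centered Gaussian with standard deviation at most $CK$. Outside an event of probability $N^{-2}$, they are all at most $CK\sqrt\Lambda$ in absolute value. Together with \eqref{eq:gordin} and \eqref{eq:coupled}, this proves Theorem \ref{theo:A}.\qed

\section{The lower bound}\label{sec:lower}

We follow the volume argument of Lov\'asz, Spencer and Vesztergombi \cite{LSV86}; the link between strong approximation and discrepancy is due to Beck \cite{Bec85}. We may assume that the $f_j$ are not all zero. Matou\v sek, Nikolov and Talwar \cite{MNT20} proved that a real matrix with $m$ rows has a square submatrix $P$, of some size $k$, such that
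\[|\det P|^{1/k}\ge c\,\gamma_2/\log2m.\]
Apply this to $(f_j(x))_{j,x}$. Let $x_1,\dots,x_k$ be the columns of $P$, and let $x_0$ be a common zero of the $f_j$. Put $\mu_0(x_0)=1/2$ and $\mu_0(x_i)=1/(2k)$ for $1\le i\le k$.

Let $\nu\in\Z^k$ count the visits to $x_1,\dots,x_k$ at times $1,\dots,n$. Restricted to the rows of $P$, the vectors $(S_n(f_j))_j$ and $(W_n(f_j))_j$ are $P(\nu-\E\nu)$ and $PG$. Here $G$ is centered Gaussian with covariance
\[n\Big(\frac1{2k}I-\frac1{4k^2}\one\one^{\mathsf T}\Big)\ge\frac n{4k}I\ge I.\]
So $G$ is the sum of a standard Gaussian vector and an independent one. By Poisson's summation formula, its density modulo $\Z^k$ is at most $\big(\sum_{l\in\Z}e^{-2\pi^2l^2}\big)^k\le1.01^k$.

If the error is at most $R$, then $G+\E\nu\in\Z^k+P^{-1}[-R,R]^k$. The image of this set in the torus has measure at most $(2R)^k/|\det P|$. For $R=|\det P|^{1/k}/5$, the event thus has probability at most $0.404^k<1/2$. This proves Theorem \ref{theo:B}.\qed

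\section{Empirical distribution functions}\label{sec:df}

We prove Theorem \ref{theo:C}. Replacing $N$ by a power depending on $D$, we may assume that $N$ is large in terms of $D$.

\paragraph{Discretization}
For $h\ge1$ and $a\le D$, let $y_1,\dots,y_{2^h-1}$ be the quantiles of orders $i2^{-h}$ of $\phi^a$ under $\mu_0$. The sets $\varnothing$, $\Omega$, $\{\phi^a<y_i\}$ and $\{\phi^a\le y_i\}$ form a nested family with at most $2^{h+1}$ members. Every set $\{\phi^a\le y\}$ lies between two members whose measures differ by at most $2^{-h}$.

Let $\Q_h$ be the set of products of $D$ indicator functions, one from each of these families. It has at most $2^{D(h+1)}$ elements, each of norm at most $M^D$. For every $x$ we can choose $q^\pm_{x,h}\in\Q_h$ with
\[q_{x,h}^-\le q_x\le q_{x,h}^+,\qquad\mu_0(q_{x,h}^+-q_{x,h}^-)\le D2^{-h}.\]
In a nested family, a point belongs to the $k$-th set exactly when the first set containing it has rank at most $k$. Lemma \ref{lemm:dyadic} and a tensor product over the $D$ coordinates give $\gamma_2(\Q_h)\le(h+2)^D$.

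Take $h=\lceil8(D+3)\log_2N\rceil$, and apply Theorem \ref{theo:A} to $\Q_h$, with a suitable power of $N$ in place of $N$. Outside an event of probability $1/(2N)$,
\begin{equation}\label{eq:grid}
\max_{k\le n}\max_{q\in\Q_h}|S_k(q)-W_k(q)|\le C_D\,\delta^{-1}(\log N)^{D+7}.
\end{equation}
Extend $W$ to the countable set $\bigcup_l\Q_l$ using its conditional law.

\paragraph{Between the grid points}
Let $f$ be the difference of two indicator functions of norm at most $M^D$, and let $\varepsilon=\mu_0(|f|)$. By \eqref{eq:cov},
\[|\mu_0(\bar f\,\Lo^k\bar f)|=|\mu_0(f\,\Lo^k\bar f)|\le\min\big(2\varepsilon,\ 2AM^De^{-\delta k}\big).\]
Bounding the minimum by the geometric mean gives $\sigma(f,f)\le C\delta^{-1}(\varepsilon AM^D)^{1/2}$.

For $l\ge h$, consider the pairs $q\in\Q_l$, $q'\in\Q_l\cup\Q_{l+1}$ with $\mu_0(|q-q'|)\le2D2^{-l}$. For $k\le n$, the variance of $W_k(q)-W_k(q')$ is at most $C_DN^{D+3}2^{-l/2}\le C_D2^{-3l/8}$. The probability that one of these differences exceeds $2^{-l/8}$ in absolute value is therefore at most
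\[4n\,2^{2D(l+2)}\exp\big(-2^{l/8}/(2C_D)\big).\]
The sum of these bounds over $l\ge h$ is less than $1/(2N)$.

By the Borel--Cantelli lemma, almost surely $W_k(q_{x,l}^+)$ converges as $l\to\infty$ for all $x$. By the variance bound, the limit is a version of $W_k(q_x)$. Outside an event of probability $1/(2N)$, it differs from both $W_k(q^-_{x,h})$ and $W_k(q^+_{x,h})$ by at most $C$, for all $x$ and all $k\le n$. On the other hand, monotonicity and $nD2^{-h}\le1$ give
\[S_k(q^-_{x,h})-1\le S_k(q_x)\le S_k(q^+_{x,h})+1.\]
With \eqref{eq:grid}, this proves the first statement.

\paragraph{Almost sure approximation}
Assume now that the constants do not depend on the starting point. For each $j\ge0$, apply the first statement to the time interval $(2^j,2^{j+1}]$, conditionally on $X_{2^j}$, with $N=\max\{2^{j+1},A,M,\delta^{-1}\}$. Only the finite-dimensional coupling \eqref{eq:grid} depends on $X_{2^j}$. It can be chosen measurably, as an optimal coupling for the continuous cost $\min(1,(\Delta-R)_+)$, where $\Delta$ and $R$ are the two sides of \eqref{eq:grid} \cite[Corollary 5.22]{Vil09}; this only increases $R$ by $1$.

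Generate the $j$-th Gaussian block from $X_{2^j},\dots,X_{2^{j+1}}$ and fresh independent randomness. Given $X_0,\dots,X_{2^j}$ and the earlier Gaussian blocks, it has a fixed law. The blocks are thus independent. Concatenated after an independent $W_1$, they form a field with the law of $W$.

By the Borel--Cantelli lemma, the error on the $j$-th block is almost surely $O(j^{D+7})$. Summing over $j\le\log_2n$ gives the second statement.\qed

\end{document}
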